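# Embedded constant mean curvature surfaces of finite total curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** R. Schoen asked whether the round sphere and the round cylinder are the only complete embedded surfaces in $\mathbb R^3$ with nonzero constant mean curvature and finite total absolute curvature. We show that they are not. There are properly embedded examples of every positive genus, with any even number $k\ge10$ of ends, and examples of genus one with six and eight ends. The proof uses gluing and a degree argument resembling Mazet's for the period problem of genus-one minimal $r$-noids.

## 1. Introduction

Let $M\subset\mathbb R^3$ be a properly embedded surface with nonzero constant mean curvature (CMC). If $M$ has finite topology, each end is exponentially asymptotic to a Delaunay unduloid [KKS]. With Huber's theorem, this shows that $\int_M|K|<\infty$ exactly when $M$ has finite topology and every end is asymptotic to a round cylinder.

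**Question (Schoen; see [GKS1]).** Are the sphere and the cylinder the only complete embedded, or Alexandrov embedded, CMC surfaces with finite total absolute curvature?

### Previous results

- The sphere is the only compact example (Alexandrov). There is none with one end (Meeks [Me]). The cylinder is the only one with two ends (Korevaar, Kusner and Solomon [KKS]). In particular, the immersed bubbletons [SW], which have two cylindrical ends, are not Alexandrov embedded.
- Große-Brauckmann, Kusner and Sullivan excluded genus zero with three ends [GKS2], and genus zero with $k\ge3$ coplanar ends [GKS3]. Barbosa and do Carmo [BC] showed that there are no further examples among regular algebraic surfaces.
- In [GKS1], Große-Brauckmann, Kusner and Sullivan proposed a family of Alexandrov embedded examples of genus one, supported by computer experiments.
- Gluing gives many embedded CMC surfaces with Delaunay ends, beginning with Kapouleas [Ka]. Every genus occurs with any number $k\ge4$ of ends [Kl]. These constructions do not make all the ends cylindrical.

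To my knowledge, no existence proof has appeared for any further example, embedded or Alexandrov embedded.

### The new result

We write $H$ for the sum of the principal curvatures. With the outward normal $\nu$, the cylinder of radius 1 and the sphere of radius 2 have $H=1$.

**Theorem 1.** *Let $g\ge1$ and let $k\ge10$ be even, or let $g=1$ and $k\in\{6,8\}$. There are infinitely many non-congruent, connected, properly embedded surfaces in $\mathbb R^3$ with $H=1$, genus $g$ and $k$ ends, each end exponentially asymptotic to a round cylinder. They satisfy $\int|K|<\infty$.*

This answers both forms of the question negatively, and shows that the number of ends does not bound the genus. We do not decide whether further examples exist with genus zero or with an odd number of ends.

### The method

Mazet [Ma] adds a handle to a minimal $r$-noid by inserting a logarithmic singularity at a movable point. He solves the equation for every position of the point, which leaves a finite-dimensional obstruction, the *period*. The period is continuous, by compactness and uniqueness, but not explicit. He renormalizes it, finds its limits under degenerations in which small catenoidal necks appear, and obtains a zero from the Brouwer degree. He also uses rotational symmetry to kill periods.

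Our proof has a similar outline, with a different obstruction. Join tangent cylinders by small necks. A neck of size $\varepsilon a$ at height $t$ on a cylinder acts as a logarithmic singularity. It excites a Delaunay oscillation whose complex amplitude is proportional to $\varepsilon ae^{it}$. Our period measures the total amplitude on each cylinder. After division by $\varepsilon$ it converges to $\sum a_ee^{it_e}$, so the oscillations from different necks can cancel. The simplest example consists of three mutually tangent skew cylinders, with contacts about $\pi$ apart along each axis.

Mazet solves his equation by conjugating Jenkins–Serrin graphs, which requires a mirror plane. For that step we instead use gluing methods in the tradition of [Ka] and Mazzeo–Pacard–Pollack [MPP]. The language of balanced, nondegenerate configurations follows [Ka] and Traizet [Tr]. The proofs below use only standard elliptic theory.

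## 2. Configurations and the period map

A *piece* is a cylinder of radius 1 or a sphere of radius 2. Its *core* is its axis or its centre. Each axis carries an arclength parameter $t$.

Let $L=\Delta+|A|^2$ be the Jacobi operator. A normal variation with speed $u$ changes $H$ at the rate $-Lu$. For a Killing field $V$, the function $V^\perp=\langle V,\nu\rangle$ satisfies $LV^\perp=0$ on a piece. On a cylinder, $L=\partial_t^2+\partial_\theta^2+1$, and the functions $V^\perp$ are exactly
$$(c_1+c_2t)\cos\theta+(c_3+c_4t)\sin\theta. \tag{1}$$

A *configuration* consists of:

- finitely many pieces $S_v$, bounding solids with disjoint interiors, with no two axes parallel;
- a weight $a_e>0$ for each pair $e=vw$ of pieces that touch.

These pairs are the edges of the *contact graph* $G$, which we require to be connected. The contact points $p_e$ are distinct.

Put $J_v=e^{it}\in\mathbb C=\mathbb R^2$ on a cylinder, and $J_v=\nu\in\mathbb R^3$ on a sphere. In both cases $LJ_v=0$. Define
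$$P_v=\sum_{e\ni v}a_eJ_v(p_e),\qquad P=(P_v)_v\in\mathbb R^N .$$
Let the *gap* $d_e$ be the distance between the two cores minus the sum of the radii. Using closest points of the cores, both $d=(d_e)_e$ and $P$ extend smoothly to all nearby positions and weights. We call the configuration

- *free* if $d$ is a submersion there;
- *balanced* if $P=0$;
- *nondegenerate* if $(d,P)$ is a submersion there.

Moving each $S_v$ by a Killing field $V_v$ changes $d_e$ at the rate $-V_v^\perp(p_e)-V_w^\perp(p_e)$. Thus freeness means that these numbers can be prescribed arbitrarily.

**Theorem 2.** *Let $\mathcal C_b$, for $b$ in a closed ball $B$, be a smooth family of free configurations with $n$ cylinders and the same contact graph $G$. For each small $\varepsilon>0$ there is a continuous map $\mathrm{Per}_\varepsilon:B\to\mathbb R^N$ with the following properties.*

(a) $\sup_B|\mathrm{Per}_\varepsilon(b)-P(\mathcal C_b)|\le C\varepsilon^{3/8}$.

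(b) *If $\mathrm{Per}_\varepsilon(b)=0$, there is a connected properly embedded surface with $H=1$, genus $b_1(G)$, and $2n$ ends, all exponentially asymptotic to cylinders. Its maximum of $|A|$ is comparable to $1/\varepsilon$.*

(c) *$\mathrm{Per}_\varepsilon(b)_v=\int_{S_v}wJ_v$ for a real function $w$ on the pieces. Suppose a finite group $\Gamma$ of rigid motions preserves each weighted configuration $\mathcal C_b$, and preserves the parameters $t$ up to sign. Then the construction can be made with $w$ invariant under $\Gamma$.*

**Corollary 3.** *A balanced nondegenerate configuration gives a surface as in (b) for every small $\varepsilon$.*

*Proof.* Since $(d,P)$ is a submersion, there is a smooth family of free configurations with $P(\mathcal C_b)=b$, for $b$ in a small ball $B$ about $0\in\mathbb R^N$. By (a), the straight homotopy from $\mathrm{Per}_\varepsilon$ to the identity has no zero on $\partial B$. Hence $\mathrm{Per}_\varepsilon$ has degree one, and it vanishes somewhere. ∎

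Sections 3–5 prove Theorem 2. Throughout, constants $C$ are independent of $\varepsilon$ and $b$.

## 3. Solving the equation up to a period

### 3.1 The approximate surface

Let $S$ be the disjoint union of the pieces. Fix $r_0<1/10$ such that the balls of radius $10r_0$ about the contact points are disjoint, and each meets only two pieces. Fix a smooth function $0\le\eta\le1$, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$.

At $p_e$ use Euclidean coordinates $(x,z)\in\mathbb R^2\times\mathbb R$, with the $z$-axis along the common normal, and put $r=|x|$. The two pieces are graphs $z=\pm q_\pm(x)$, where
$$q_\pm\ge0,\qquad q_\pm=\tfrac12\langle A_\pm x,x\rangle+O(r^3).$$
Since no two axes are parallel, $A_++A_-$ is positive definite and $q_++q_-\ge r^2/C$.

Put $\tau=\varepsilon a_e$. Over $r\le 2r_0$, replace the two graphs by the graphs $z=\pm F_\pm(x)$, $r\ge\tau$, where
$$F_\pm=\kappa+\big(1-\eta(r/2\tau)\big)q_\pm,\qquad \kappa=\eta(r/r_0)\,\tau\operatorname{arccosh}(r/\tau).$$
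For $r\le2\tau$ they form a piece of the catenoid of waist radius $\tau$. Doing this at every contact gives a smooth, connected, embedded surface $\Sigma$, to which $\nu$ extends. It has $2n$ ends and genus $b_1(G)$.

We identify $\Sigma$ with $S$ by vertical projection where $r\ge4\tau$. In the same way we identify each neck with the catenoid where $r\le r_0$.

**Cutoffs.** Choose $t_0$ so that, on each cylinder, the ends $\pm t\ge t_0$ avoid the balls above. Let the index $j$ run over the necks and the ends. Put $\chi_j=\eta(r/3r_0)$ for a neck and $\chi_j=1-\eta(|t|/t_0)$ for an end, extended by zero. Let $\zeta=1-\sum\chi_j$.

The supports of $\zeta$ and $d\chi_j$ lie in a compact region where $\Sigma=S$. For $c=(c_v)\in\mathbb R^N$ define
$$w_c=\zeta\,\langle c_v,J_v\rangle\quad\text{on }S_v .$$

**Norms.** Let $\rho=r$ on the neck regions $r\le3r_0$, and $\rho=3r_0$ elsewhere. Let $\omega=e^{-|t|}$ on the ends, and $\omega=\rho^{5/4}$ elsewhere. Write $|\cdot|_{l,p}$ for the $C^{l,1/2}$ norm on the geodesic disc of radius $1/10$ about $p$, after dilating the surface by $1/\rho(p)$. These dilated discs have uniformly bounded geometry. Set
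$$\|\phi\|_2=\sup_p\frac{|\phi|_{2,p}}{\omega(p)},\qquad \|f\|_0=\sup_p\frac{\rho(p)^2|f|_{0,p}}{\omega(p)} .$$
We use the same norms on $S$ punctured at the contact points. On a complete catenoid we use them with $\rho=r$ and $\omega=r^{5/4}$. The pointwise estimates in this section also hold for the corresponding scaled Hölder norms.

**The error.** Let $E=H_\Sigma-1$. The mean curvature of each sheet is
$$\mathcal H(F)=\operatorname{div}\frac{\nabla F}{\sqrt{1+|\nabla F|^2}}=a(\nabla F):\nabla^2F,\qquad\text{where } |Da(p)|\le C|p| .$$
On $r\le4\tau$ we have $E=O(1)$. On $4\tau\le r\le r_0$ we have $\mathcal H(q)=1$ and $\mathcal H(\kappa)=0$, where $q=q_\pm$. Hence there
$$|E|\le C(|\nabla q|+|\nabla\kappa|)\big(|\nabla\kappa||\nabla^2q|+|\nabla q||\nabla^2\kappa|\big)\le C(\varepsilon+\varepsilon^2/r^2).$$
On $r_0\le r\le2r_0$ we have $E=O(\varepsilon|\log\varepsilon|)$, and elsewhere $E=0$. Therefore
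$$\|E\|_0\le C\varepsilon^{3/4}. \tag{2}$$

### 3.2 The linear problem

For a family $V=(V_j)$ of Killing fields, one for each neck and each end, put
$$DV=\sum_jL_S(\chi_jV_j^\perp).$$
This is supported in the supports of the $d\chi_j$, so it is also a function on $\Sigma$.

**Lemma 4.** *On the punctured surface $S$ there is a linear map $f\mapsto(\phi,V,c)$ with*
$$L_S\phi+DV+w_c=f,\qquad \|\phi\|_2+|V|+|c|\le C\|f\|_0 .$$

*Proof.* The matrix $\int_{S_v}\zeta\,J_v\otimes J_v$ is positive definite. So there is a unique $c$ such that $f'=f-w_c$ satisfies
$$\int_{S_v}f'J_v=0\quad\text{for all }v. \tag{3}$$
Note that $f'\in L^2$. We first solve $Lu=f'$ on each unpunctured piece.

On a sphere, the components of $\nu$ span $\ker L$. By (3) there is a unique solution orthogonal to this kernel.

On a cylinder, convolve $f'$ with the fundamental solution
$$\frac{\sin|t|}{4\pi}+\frac{|t|\cos\theta}{2\pi}-\sum_{m\ge2}\frac{e^{-\sqrt{m^2-1}\,|t|}}{2\pi\sqrt{m^2-1}}\cos m\theta .$$
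The series is in $L^2$ and decays like $e^{-\sqrt3|t|}$, so it contributes $O(e^{-|t|})$ to $u$. On each end, the second term contributes a function of the form (1), plus $O(e^{-|t|})$. If $f'_0$ denotes the angular mean of $f'$, the first term contributes
$$\frac12\int_{\mathbb R}\sin(t-s)f'_0(s)\,ds+\int_t^\infty\sin(s-t)f'_0(s)\,ds .$$
The first integral vanishes by (3), and the second is $O(e^{-t})$ as $t\to+\infty$. The other end is symmetric. Thus on each end $u$ is a function of the form (1), plus $O(e^{-|t|})$.

Near a contact point, $|\Delta u|\le C\|f\|_0r^{-3/4}$. In isothermal coordinates, split the Newtonian potential at $|y|=2|x|$. This gives $|\nabla u(x)-\nabla u(0)|\le C\|f\|_0r^{1/4}$. Hence $u$ differs from its 1-jet at $p_e$ by $O(r^{5/4})$.

By freeness, we can add the normal part of a Killing field on each piece so that, at every contact, the two values of $u$ are opposite.

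At a contact, consider the Killing fields
$$V(x,z)=(\xi-z\xi',\ s+\xi'\cdot x),\qquad \xi,\xi'\in\mathbb R^2,\ s\in\mathbb R.$$
On the two sheets,
$$V^\perp=\mp s+(A_\pm\xi\mp\xi')\cdot x+O(r^2).$$
Since $A_++A_-$ is invertible, exactly one such field $V_j$ matches the 1-jets of $u$ on both sheets. For each end, choose $V_j$ with $u-V_j^\perp=O(e^{-|t|})$. Whenever a Killing field is not uniquely determined, take the solution of least norm.

Now put $\phi=u-\sum\chi_jV_j^\perp$. It solves the equation, and $|\phi|\le C\|f\|_0\,\omega$. Scaled Schauder estimates give the bound on $\|\phi\|_2$. ∎

The next lemma and its proof are essentially from [MPP].

**Lemma 5.** *On the catenoid of waist radius $\tau$, the operator $L$ has a right inverse with $\|\phi\|_2\le C\|f\|_0$, where $C$ is independent of $\tau$.*

*Proof.* By scaling, take $\tau=1$. With $r=\cosh s$, the equation is
$$\phi_{ss}+\phi_{\theta\theta}+2\operatorname{sech}^2\!s\;\phi=f\cosh^2s .$$
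The right side is at most $C\|f\|_0\cosh(5s/4)$ in absolute value. We solve for each Fourier mode $m$.

For $|m|\le1$, take zero Cauchy data at $s=0$. The potential is integrable, so by Gronwall's inequality the propagator from $s'$ to $s$ is $O(e^{|s-s'|})$. The solution is therefore $O(\|f\|_0e^{5|s|/4})$.

For $|m|\ge2$ the maximum principle holds, and
$$(\partial_s^2-m^2+2\operatorname{sech}^2s)\cosh(5s/4)\le-\big(m^2-\tfrac{57}{16}\big)\cosh(5s/4).$$
This barrier gives a solution bounded by $Cm^{-2}\|f\|_0\cosh(5s/4)$. It is unique with this growth, by comparison with $\cosh(4s/3)$. Sum over $m$ and apply Schauder estimates. ∎

**Lemma 6.** *For small $\varepsilon$, the operator $\mathcal L(\phi,V,c)=L_\Sigma\phi+DV+w_c$ on $\Sigma$ has a right inverse $\mathcal R$ of norm at most $C$.*

*Proof.* Write $f=f_S+\sum_ef_e$, where $f_e=\eta(r/\sqrt\varepsilon)f$ on the neck $e$. Lemma 4 applied to $f_S$ gives $(\phi_S,V,c)$. Lemma 5 applied to $f_e$ gives $\phi_e$.

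We patch these with logarithmic cutoffs, as in [DK]. Choose fixed smooth functions of $\log r/\log\varepsilon$ such that

- $\beta_S=0$ for $r\le\varepsilon^{4/5}$, and $\beta_S=1$ outside the regions $r\le\varepsilon^{3/5}$;
- $\beta_e=1$ for $r\le\varepsilon^{2/5}$ on the neck $e$, and $\beta_e=0$ outside its region $r\le\varepsilon^{1/5}$.

They satisfy $r^l|\nabla^l\beta|\le C_l/|\log\varepsilon|$ for $l\ge1$. Define
$$\mathcal R_0f=\Big(\beta_S\phi_S+\sum_e\beta_e\phi_e,\ V,\ c\Big).$$

For $r\ge4\tau$, the graphs defining $\Sigma$ and $S$ differ by $\kappa$. We have $r^{l-1}|\nabla^l\kappa|\le C_l\,\varepsilon|\log\varepsilon|/r$ for $l\ge1$. Thus, for any function $u$,
$$r^2|(L_\Sigma-L_S)u|_{0,p}\le C\,\frac{\varepsilon|\log\varepsilon|}{r}\,|u|_{2,p}. \tag{4}$$
For $r\le r_0$, the surface $\Sigma$ differs from the catenoid by $(1-\eta(r/2\tau))q_\pm$. In the same way,
$$r^2|(L_\Sigma-L_{\rm cat})u|_{0,p}\le Cr\,|u|_{2,p}.$$

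Now $\mathcal L\mathcal R_0f-f$ consists of these operator differences, on the supports of the respective cutoffs, and of commutators with the cutoffs. Therefore
$$\|\mathcal L\mathcal R_0f-f\|_0\le C\big(\varepsilon^{1/5}|\log\varepsilon|+|\log\varepsilon|^{-1}\big)\|f\|_0 .$$
Take $\mathcal R=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}$, where the inverse is given by a Neumann series. ∎

### 3.3 The nonlinear problem

For small $(\phi,V)$ define maps $\Sigma\to\mathbb R^3$ by
$$Y(p)=p+\phi(p)\nu(p),\qquad Z=Y+\sum_j\chi_j\,\big(\exp(V_j)\circ Y-Y\big).$$
Thus $Z$ is the normal graph of $\phi$, with each neck and each end moved rigidly. Write its mean curvature as
$$H_Z=H_\Sigma-L_\Sigma\phi-DV+Q(\phi,V).$$
Then $Q(0)=0$. For $y=(\phi,V)$ and $y'$ in a fixed small ball, we claim that
$$\|Q(y)-Q(y')\|_0\le C(\|y\|+\|y'\|)\,\|y-y'\|. \tag{5}$$

On the supports of the $d\chi_j$ this is Taylor's theorem. There $\Sigma=S$ has constant mean curvature, so tangential displacements make no first-order contribution.

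Elsewhere $H_Z$ does not depend on $V$. After dilation by $1/\rho$, the graph function has size at most $(\omega/\rho)\|\phi\|_2$. The quadratic remainder in the undilated mean curvature thus carries the factor $\omega^2/\rho^3$. Since $\omega/\rho\le C$, this is at most $C\omega/\rho^2$, which proves (5).

By (2), (5) and Lemma 6, the map $f\mapsto E+Q(\mathcal Rf)$ is a contraction of a fixed small ball. Let $f$ be its unique fixed point, and put $(\phi,V,c)=\mathcal Rf$. Then
$$H_Z=1+w_c,\qquad \|\phi\|_2+|V|+|c|\le C\varepsilon^{3/4}. \tag{6}$$
Define the renormalized period by
$$\mathrm{Per}_\varepsilon(b)_v=-\frac1{2\pi\varepsilon}\int_{S_v}w_cJ_v .$$
It vanishes exactly when $c=0$, and then $H_Z=1$.

**Continuity.** Fix $\varepsilon$. Identify the surfaces $\Sigma$ by diffeomorphisms that depend smoothly on $b$ and are rigid motions on the ends. Let $b_l\to b$. A subsequence of the corresponding fixed points converges locally uniformly to some $f$ with $\|f\|_0\le C\varepsilon^{3/4}$.

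The operator $\mathcal R_0$ is built from cutoffs, Green operators, and least-norm solutions of linear systems of constant rank. All of these depend continuously on $b$. By dominated convergence and the Schauder bounds, $\mathcal R_0$ passes to the limit along bounded, locally uniformly convergent sequences, with convergence in $C^2_{\rm loc}$. So does $\mathcal R$, because its Neumann series converges uniformly.

Hence $f$ is the unique fixed point for $b$. It follows that $c$, and therefore $\mathrm{Per}_\varepsilon$, is continuous.

**Symmetry.** In the situation of Theorem 2(c), the group $\Gamma$ preserves $\Sigma$ and permutes the $\chi_j$. The function $E$ is invariant, and $\mathcal L$ and $Q$ are equivariant. Replace $\mathcal R$ by its average over $\Gamma$, which is again a bounded right inverse. The fixed point is then invariant, and so is $w_c$. This proves (c).

## 4. The limit of the period map

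We prove Theorem 2(a). On $S_v$, let $\gamma=1-\eta(r/\sqrt\varepsilon)$ near each contact point and $\gamma=1$ elsewhere. Put $\psi=\gamma J_v$. On the support of $\psi$, our equation reads
$$w_c=E-DV-L_S\phi-(L_\Sigma-L_S)\phi+Q .$$
Multiply by $\psi$ and integrate over $S_v$. The left side gives $\int w_cJ_v$. We treat the terms on the right in turn.

**The term $DV$** contributes zero. Indeed $\psi=J_v$ on its support. For a neck, integrate by parts and use $LJ_v=0$. For an end, $L(\chi_jV_j^\perp)$ has zero angular mean by (1), while $J_v$ is independent of $\theta$.

**The term $L_S\phi$** gives $\int\phi\,L_S\psi$, since $\phi$ decays on the ends. The function $L_S\psi$ is $O(1/\varepsilon)$. It is supported in the annuli $\sqrt\varepsilon\le r\le2\sqrt\varepsilon$, which have area $O(\varepsilon)$. There $|\phi|\le C\varepsilon^{3/4}\varepsilon^{5/8}$. So this term is $O(\varepsilon^{11/8})$.

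**The term $(L_\Sigma-L_S)\phi$** is supported in $r\le2r_0$. By (4) and (6) it is at most $C\varepsilon^{7/4}|\log\varepsilon|\,r^{-7/4}$. Its contribution is $O(\varepsilon^{7/4}|\log\varepsilon|)$.

**The term $Q$** contributes $O(\varepsilon^{3/2})$, by (5), (6) and the integrability of $\omega/\rho^2$.

**The term $E$** is the main one. For $\sqrt\varepsilon\le r\le2r_0$ we have $E=\mathcal H(q+\kappa)-\mathcal H(q)$. The vertical displacement $\kappa$ has outward normal component $-\kappa/W$, where $W=\sqrt{1+|\nabla q|^2}$. Hence
$$E=L_S(\kappa/W)+O\big(|\nabla\kappa|^2+(r+|\nabla\kappa|)|\nabla\kappa||\nabla^2\kappa|\big).$$
In this range $|\nabla\kappa|\le Cr$. The remainder is therefore $O(\varepsilon^2|\log\varepsilon|^2r^{-2})$, and its integral is $O(\varepsilon^2|\log\varepsilon|^3)$.

Integration by parts turns the main part into $\int(\kappa/W)L_S\psi$. On the annulus $\sqrt\varepsilon\le r\le2\sqrt\varepsilon$ about $p_e$,
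$$\kappa=\tau\log(2r/\tau)+O(\varepsilon^2),\qquad L_S\psi=J_v(p_e)\Delta_x\gamma+O(\varepsilon^{-1/2}),\qquad dA=W\,dx .$$
The function $\gamma-1$ has compact support and equals $-1$ at the origin. So
$$\int\log(2r/\tau)\,\Delta_x\gamma\,dx=-2\pi .$$
The contact $e$ thus contributes $-2\pi\varepsilon a_eJ_v(p_e)+O(\varepsilon^{3/2}|\log\varepsilon|)$.

Adding all the terms gives
$$\int_{S_v}w_cJ_v=-2\pi\varepsilon P_v+O(\varepsilon^{11/8}),$$
which is (a).

## 5. Embeddedness

We prove Theorem 2(b). By (6),
$$|dZ-\mathrm{id}|\le C\varepsilon^{3/4},\qquad |Z(p)-p|\le C\varepsilon^{3/4}(1+|p|). \tag{7}$$
So $Z$ is a proper immersion. We show that it is injective.

Cut $\Sigma$ along the waist circles into parts $\Sigma_v$, one for each piece. Near a contact, $\Sigma_v$ consists of a graph of bounded slope over the exterior of a round disc, and a scaled copy of a fixed catenoid collar. Hence intrinsic distance on $\Sigma_v$ is at most $C$ times Euclidean distance. The same holds on each two-sided collar $r\le4\tau$. By the first estimate in (7), $Z$ is injective on each of these sets.

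Now let $p\in\Sigma_v$ and $p'\in\Sigma_w$ with $v\ne w$. Suppose first that they do not lie in a common neck region $r\le3r_0$. The pieces meet only at the contact points and no two axes are parallel, so
$$|p-p'|\ge(1+|p|+|p'|)/C .$$
The second estimate in (7) gives $Z(p)\ne Z(p')$.

It remains to consider points on opposite sheets of one neck region, with $r=r(p)\ge r(p')$ and $r\ge4\tau$. We claim that
$$|p-p'|\ge(\varepsilon+r^2)/C .$$
This is clear if their horizontal distance is at least $r/2$. Otherwise it follows from $F_++F_-\ge(\varepsilon+r^2)/C$ and the bounded slope of the sheets on $r\ge2\tau$. On the other hand, (6) and Young's inequality give
$$|\phi(p)|+|\phi(p')|\le C\varepsilon^{3/8}\cdot\varepsilon^{3/8}(r^2)^{5/8}\le C\varepsilon^{3/8}(\varepsilon+r^2).$$
Thus $Y(p)\ne Y(p')$. On this region $Z$ is $Y$ followed by a single rigid motion, so $Z(p)\ne Z(p')$.

Hence $Z$ is a proper embedding. If $\mathrm{Per}_\varepsilon(b)=0$, its image has $H=1$, and is smooth by elliptic regularity. Each end is a rigid image of a normal graph over a half-cylinder, with graph function $O(e^{-|t|})$ in $C^2$. In particular $K=O(e^{-|t|})$ there, and $\int|K|<\infty$.

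Finally, $|A|\le C/\rho\le C/\varepsilon$ everywhere. Each collar, dilated by $1/\tau$, is $C^2$-close to a piece of the unit catenoid. So $\max|A|$ is comparable to $1/\varepsilon$. This completes the proof of Theorem 2. ∎

## 6. Genus one

Let $n\ge3$. For $0<\alpha<\pi/2$ and $R>0$, consider the line
$$\ell_0(t)=(R,\ t\cos\alpha,\ t\sin\alpha)$$
and its images under rotation about the $z$-axis through multiples of $2\pi/n$. No two of these $n$ lines are parallel. They are permuted by the dihedral group $\Gamma$ generated by these rotations and by the half-turn about the $x$-axis. That half-turn sends $\ell_0(t)$ to $\ell_0(-t)$.

The line $\ell_0$ and its rotation through $2\beta$ are exchanged by the half-turn about the axis $\mathbb R(\cos\beta,\sin\beta,0)$. The squared distance from $\ell_0(t)$ to this axis is
$$(t\cos\alpha\cos\beta-R\sin\beta)^2+t^2\sin^2\alpha .$$
The shortest segment from $\ell_0$ to the axis, together with its image under the half-turn, is the common perpendicular of the two lines. Minimizing in $t$, its length and its foot on $\ell_0$ are
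$$\frac{2R\sin\alpha\sin\beta}{\sqrt{1-\cos^2\alpha\sin^2\beta}}\qquad\text{and}\qquad t=\frac{R\cos\alpha\sin\beta\cos\beta}{1-\cos^2\alpha\sin^2\beta}.$$
The length increases strictly with $\sin\beta$, so neighbouring lines are the closest pairs.

Set $\beta=\pi/n$ and choose $R=R(\alpha)$ to make this length 2. The unit cylinders about the lines, with all weights 1, form a configuration $\mathcal C_\alpha$ whose contact graph is an $n$-cycle. On each cylinder the contacts lie at $t=\pm T(\alpha)$, where
$$T(\alpha)=\frac{\cot\alpha\,\cos(\pi/n)}{\sqrt{1-\cos^2\alpha\,\sin^2(\pi/n)}} .$$
The functions (1) take arbitrary values at two points with different $t$. Hence $\mathcal C_\alpha$ is free. Also $P_v=2\cos T(\alpha)$ for every $v$.

The function $T$ decreases from $\infty$ to 0. Let $B$ be the interval on which $\pi/4\le T\le3\pi/4$. By Theorem 2(c), the $n$ components of $\mathrm{Per}_\varepsilon(\alpha)$ are equal, by the rotations, and real, by the half-turn. By (a), their common value tends to $\sqrt2$ at one endpoint of $B$ and to $-\sqrt2$ at the other.

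So $\mathrm{Per}_\varepsilon$ has a zero for every small $\varepsilon$. This gives surfaces of genus one with $2n$ cylindrical ends, for every $n\ge3$.

## 7. Higher genus

**Proposition 7.** *For $n\ge5$ and $g\ge2$ there is a balanced nondegenerate configuration with $n$ cylinders and $b_1(G)=g$.*

We use two cycles of cylinders that share one cylinder. The remaining genus comes from chains of spheres, arranged like a suspension bridge. Put $m=g-3$ if $g\ge3$. If $g=2$, take $m=0$ in Step 1, then discard the web and every condition involving it.

### Step 1. A skeleton of lines and segments

Let $\ell_0$ be the $z$-axis. For small $h>0$ put
$$x_j=(\cosh jh,\ \sinh jh,\ jh),\qquad 0\le j\le m+1 .$$
The *web* consists of the cable segments $[x_j,x_{j+1}]$ for $0\le j\le m$, and the hangers from $x_j$ to $(0,0,jh)$ for $1\le j\le m$. We call these segments *strands*, and the points $x_1,\dots,x_m$ *nodes*. We have
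$$x_{j+1}-2x_j+x_{j-1}=(2\cosh h-2)(\cosh jh,\ \sinh jh,\ 0).$$
So there are positive *tensions* $\sigma_s$ on the strands which are in equilibrium: at each node, the outgoing unit vectors weighted by the tensions sum to zero. The three strands at a node are pairwise nonparallel. Their angles tend to $\pi/2,\pi/2,\pi$ as $h\to0$. Fix $h<1$ so small that all these angles exceed $\pi/3$.

Let $\ell_1$ be the line through $x_0$ that is perpendicular to the first cable segment and meets $\ell_0$. Define $\ell_2$ in the same way at $x_{m+1}$. They meet $\ell_0$ at the heights
$$\frac{\cosh h-1}{h}<h\qquad\text{and}\qquad (m+1)h+\frac{\cosh((2m+2)h)-\cosh((2m+1)h)}{h}>(m+1)h .$$
The polar angle about $\ell_0$ increases strictly along the cable and stays in $[0,\pi/4)$. It follows that $\ell_1$ and $\ell_2$ are skew, and that they meet the web only at $x_0$ and $x_{m+1}$ respectively.

Add a generic line $\ell_3$ in the plane of $\ell_0$ and $\ell_1$. These three lines bound a triangle. Next join a generic point of $\ell_2$ to a generic point of $\ell_0$ by a generic polygonal path with $n-4$ segments, and extend the segments to lines. Together with $\ell_0$ and $\ell_2$, they form a second closed polygon.

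We now have $n$ lines. By genericity:

- two lines are skew unless they carry consecutive sides of one of the polygons;
- the web meets the lines only at its $m+2$ free ends;
- all these incidence points are distinct.

### Step 2. Two submersion statements

Let the lines move. For each of the $n+1$ consecutive pairs, let $\delta_e$ be the signed distance between the lines, and mark the feet of their common perpendicular. There are four feet on $\ell_0$ and two on every other line. On each line, measure $t$ from one chosen foot, and let $\lambda$ list the coordinates of all the remaining feet.

**Claim.** *The map $(\delta,\lambda)$ is a submersion at the skeleton.*

Each consecutive pair $e$ contains a line other than $\ell_0$. Turn that line about its other foot, out of the plane of the pair. This changes $\delta_e$ at a nonzero rate and changes no other component of $\delta$.

It remains to vary $\lambda$ while keeping $\delta=0$, which we do by moving the vertices of the polygons. The four vertices on $\ell_0$ slide freely. With these fixed, the lengths of the other sides have independent differentials in the remaining vertices. Indeed, a linear relation among the differentials would give, at each remaining vertex, a relation between two nonparallel side directions. This proves the claim.

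For the web we use the following lemma. Its proof is the energy argument for spider webs from rigidity theory [Co].

**Lemma 8.** *Consider a tree of strands whose interior vertices $x=(x_j)$ are free nodes. Its terminal strands end perpendicularly on the pairwise nonparallel lines $\ell_0,\ell_1,\ell_2$, with exactly one end on each of $\ell_1$ and $\ell_2$. Let $l=(l_s)$ be the strand lengths, and put $\mathcal F=\nabla_x\sum_s\sigma_sl_s$. Assume that:*

1. *$\mathcal F=0$ and all $\sigma_s>0$;*
2. *each node has two strands, or three pairwise nonparallel strands;*
3. *rotating $\ell_1$ about $\ell_0$ changes the length of the strand ending on $\ell_1$ at a nonzero rate.*

*Then $(l,\mathcal F)$ is a submersion as a function of the nodes, the tensions and the angle of this rotation.*

*Proof.* Put $M=\partial l/\partial x$ and $\mathcal A=\sum\sigma_s\nabla_x^2l_s$. Suppose a covector $(y,\xi)$ annihilates the image of the differential. Variations of the tensions and of the nodes give
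$$M\xi=0,\qquad M^{T}y+\mathcal A\xi=0 .$$
Hence $\langle\mathcal A\xi,\xi\rangle=0$.

Each $l_s$ is the norm of an affine function of $x$. Its linear part $\Lambda_s$ is a difference of two nodes, or the projection of a node orthogonally to a line. Since $M\xi=0$,
$$0=\langle\mathcal A\xi,\xi\rangle=\sum_s\sigma_s|\Lambda_s\xi|^2/l_s .$$
Thus $\xi$ takes the same value at all nodes, and this value is parallel to both $\ell_1$ and $\ell_2$. So $\xi=0$.

Then $M^Ty=0$, which says that $y$ is a system of equilibrium tensions. By assumption 2, $y$ is a multiple of $\sigma$. By assumption 3, $y=0$. If there are no nodes, only this last step is needed. ∎

Our web satisfies these assumptions; the rate in assumption 3 is $-\sinh h/|x_1-x_0|$. Rotating $\ell_1$ and $\ell_3$ together about $\ell_0$ preserves $(\delta,\lambda)$. Together with the claim, this shows that
$$(\delta,\lambda,l,\mathcal F)\ \text{ is a submersion in the lines, nodes and tensions.} \tag{8}$$

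### Step 3. Thickening

Let $R$ be large. By (8), we can perturb the skeleton and the tensions by $O(1/R)$, and then dilate by $R$, so that:

- $\mathcal F=0$, and $\delta_e=2$ for all consecutive pairs;
- on each line other than $\ell_0$, the feet have $t\equiv0,\pi\pmod{2\pi}$;
- on $\ell_0$, the feet of the triangle have $t\equiv0,\pi$, and those of the second polygon have $t\equiv\pi/2,3\pi/2\pmod{2\pi}$;
- a strand with $i\in\{0,1,2\}$ ends on lines has length $\equiv3i\pmod4$.

Place a unit cylinder about each line and a sphere of radius 2 at each node. By the last condition, each strand can be filled exactly with a straight chain of tangent spheres of radius 2. The chain touches a cylinder wherever the strand ends on a line.

There are no further contacts or overlaps. Disjoint lines and strands of the skeleton are now at distance at least $R/C$. Chains leave cylinders perpendicularly. Chains at a common node make angles greater than $\pi/3$.

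The contact graph of the cylinders has first Betti number 2. Attaching a tree at $m+2$ places raises it to $m+3=g$.

### Step 4. Balancing

Give the contacts between cylinders weights $a_e$, and give all other contacts weights $\mu\sigma_e$. Initially $a_e=1$, and $\sigma_e$ is the tension of the strand containing the contact. Split $P$ into its cylinder and sphere components, and consider
$$\Phi_\mu=(d,\ P^{\rm cyl},\ \mu^{-1}P^{\rm sph})$$
as a function of the positions, the $a_e$ and the $\sigma_e$. It extends smoothly to $\mu=0$. By Step 3, $\Phi_0$ vanishes at our configuration. We show that $\Phi_0$ is a submersion there.

Let $\Phi'$ consist of the gaps between cylinders and of $P^{\rm cyl}$. At $\mu=0$ it depends only on the axes and the $a_e$. The claim of Step 2 persists under small perturbation and dilation, so $\delta$ and $\lambda$ can be varied independently. Varying $\delta$ controls the gaps. For $v\ne0$,
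$$P_v=a_e+a_{e'}e^{i\lambda_v},\qquad dP_v=da_e-da_{e'}-i\,d\lambda_v .$$
The imaginary parts are controlled by the $\lambda_v$. The real parts can be prescribed successively along each polygon, starting from $\ell_0$. Finally, varying the coordinates of the feet on $\ell_0$ with phases $\pi$ and $3\pi/2$ changes $P_0$ in the independent directions $-i$ and $1$. It changes no other component of $\Phi'$. Thus $\Phi'$ is a submersion.

Now regard every sphere centre as a node, and every contact involving a sphere as a strand. Up to signs and additive constants, the remaining components of $\Phi_0$ are the map $(l,\mathcal F)$ of Lemma 8 for this subdivided web. Assumptions 1 and 2 hold, and assumption 3 persists for large $R$. The variations in that lemma preserve $\Phi'$, provided we rotate $\ell_3$ together with $\ell_1$. Hence $\Phi_0$ is a submersion.

By the implicit function theorem, for small $\mu>0$ the map $\Phi_\mu$ has a nearby zero at which it is a submersion. This zero is a balanced nondegenerate configuration with positive weights and the same contact graph. Proposition 7 follows. ∎

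### Proof of Theorem 1

Put $n=k/2$. For $g=1$ use Section 6. For $g\ge2$ use Proposition 7 and Corollary 3. In each case we obtain a surface with the required properties for every small $\varepsilon$. Since $\max|A|$ is comparable to $1/\varepsilon$, infinitely many of these surfaces are pairwise non-congruent. ∎

## References

[BC] J. L. M. Barbosa, M. do Carmo, *On regular algebraic surfaces of $\mathbb R^3$ with constant mean curvature*, arXiv:1403.7029.

[Co] R. Connelly, *Rigidity and energy*, Invent. Math. 66 (1982).

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[GKS1] K. Große-Brauckmann, R. Kusner, J. Sullivan, *Constant mean curvature surfaces with cylindrical ends*, in Mathematical Visualization, Springer, 1998.

[GKS2] K. Große-Brauckmann, R. Kusner, J. Sullivan, *Triunduloids: embedded constant mean curvature surfaces with three ends and genus zero*, J. reine angew. Math. 564 (2003); arXiv:math/0102183.

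[GKS3] K. Große-Brauckmann, R. Kusner, J. Sullivan, *Coplanar constant mean curvature surfaces*, Comm. Anal. Geom. 15 (2007); arXiv:math/0509210.

[Ka] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990), 239–330.

[Kl] S. Kleene, *Constant mean curvature surfaces with prescribed finite topologies*, arXiv:2309.08344.

[KKS] N. Korevaar, R. Kusner, B. Solomon, *The structure of complete embedded surfaces with constant mean curvature*, J. Differential Geom. 30 (1989).

[Ma] L. Mazet, *The Plateau problem at infinity for horizontal ends and genus 1*, arXiv:math/0312080.

[Me] W. Meeks, *The topology and geometry of embedded surfaces of constant mean curvature*, J. Differential Geom. 27 (1988).

[MPP] R. Mazzeo, F. Pacard, D. Pollack, *Connected sums of constant mean curvature surfaces in Euclidean 3 space*, J. reine angew. Math. 536 (2001); arXiv:math/9905077.

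[SW] I. Sterling, H. Wente, *Existence and classification of constant mean curvature multibubbletons of finite and infinite type*, Indiana Univ. Math. J. 42 (1993).

[Tr] M. Traizet, *An embedded minimal surface with no symmetries*, J. Differential Geom. 60 (2002).
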